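# Quantum Unique Ergodicity with a power saving for half-integral weight newforms of large level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a Kohnen newform of fixed half-integral weight and level $4N$, with $N$ prime, and push its mass forward to $\Gamma_0(4)\backslash\mathbb H$ by $z\mapsto Nz$. We show that subconvexity for twists of the symmetric square of the Shimura lift of $g$ forces this measure to equidistribute with a power saving in $N$. In particular, the Lindelöf Hypothesis gives a power saving for every newform. Unconditionally, we obtain a power saving for all but $O(X^\varepsilon)$ of the newforms with $N\le X$. The proof rewrites a shifted convolution sum of coefficients of $g$ as the integral of its Shimura lift against an automorphic kernel on the metaplectic group.

## 1. Introduction

### 1.1. Quantum Unique Ergodicity

The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak was proved for Hecke–Maaß forms on the modular surface by Lindenstrauss [Li] and Soundararajan [So]. For holomorphic forms, Holowinsky and Soundararajan [HS] treated large weight and Nelson [N1] treated large squarefree level. The latter two proofs save a power of a logarithm, as do the recent effective results for Maaß forms [Hu, Ze]. Watson's formula [Wa] shows that subconvexity would give a power saving.

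In half-integral weight no such formula is known, and the Fourier coefficients are not multiplicative. Lester and Radziwiłł [LR] proved QUE in the weight and eigenvalue aspects under the Generalized Riemann Hypothesis (GRH). They bound a shifted convolution sum by taking absolute values, so even GRH saves only a power of a logarithm. Related work on Saito–Kurokawa lifts [JLS] also assumes GRH. Two questions are raised in [LR]: whether a power saving is possible, and whether anything can be proved unconditionally. We address both in the level aspect, by finding cancellation in the shifted convolution sum.

### 1.2. Half-integral weight newforms

#### 1.2.1. Setting

Fix an integer $k\ge1$ and let $N$ be an odd prime. By a *newform* we mean a Hecke eigenform
$$g(z)=\sum_{n\ge1}c(n)e(nz),\qquad c(n)=b(n)\,n^{k/2-1/4},$$
in the new part of Kohnen's plus space of weight $k+\frac12$ on $\Gamma_0(4N)$ [K1]. Thus $c(n)=0$ unless $(-1)^kn\equiv0,1\pmod 4$. Up to scalars, these forms correspond bijectively to the normalized newforms $f=\sum a(n)e(nz)$ of weight $2k$ and level $N$. There are $\asymp X^2/\log X$ of them with $N\le X$.

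We take the $c(n)$ real and scale $g$ so that
$$\mu_g(\Psi)=\iint_{\Gamma_0(4N)\backslash\mathbb H}\Psi(Nz)\,y^{k+1/2}|g(z)|^2\,\frac{dx\,dy}{y^2}$$
defines a probability measure on $\Gamma_0(4)\backslash\mathbb H$. Let $\mu$ be the hyperbolic probability measure on that surface, and put $\|\Psi\|_*=\|\Psi\|_\infty+\|\Delta\Psi\|_\infty$.

#### 1.2.2. Results

Our first result is unconditional.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ such that all but $O_{k,\varepsilon}(X^\varepsilon)$ of the newforms $g$ with $N\le X$ satisfy*
$$\mu_g(\Psi)=\mu(\Psi)+O_{k,\varepsilon}\big(\|\Psi\|_*N^{-\delta}\big)\qquad\text{for all }\Psi\in C_c^\infty(\Gamma_0(4)\backslash\mathbb H).$$
*In particular, for all but $O_{k,\varepsilon}(X^\varepsilon)$ primes $N\le X$ this holds for every newform of level $4N$.*

It follows from a theorem about individual forms. For $0<\eta\le\frac1{10}$ we say that $f$ satisfies $\mathrm S(\eta)$ if
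$$|L(\tfrac12,\operatorname{Sym}^2f\times\pi)|\le N^{d/2-\eta}$$
for every unitary Hecke character $\pi$ (where $d=1$) and every cuspidal representation $\pi$ of $\mathrm{PGL}_2$ (where $d=2$) of analytic conductor $C(\pi)\le N^\eta$. The convexity exponent is $d/2$.

**Theorem 2.** *There is $\kappa=\kappa(k)>0$ such that, if $f$ satisfies $\mathrm S(\eta)$, then*
$$\mu_g(\Psi)=\mu(\Psi)+O_{k,\eta}\big(\|\Psi\|_*N^{-\kappa\eta}\big)\qquad\text{for all }\Psi\in C_c^\infty(\Gamma_0(4)\backslash\mathbb H).$$

This is the implication that Watson's formula provides in integral weight. Any subconvex bound in $N$ with polynomial dependence on $C(\pi)$ gives $\mathrm S(\eta)$ for some $\eta$ and all large $N$. In particular:

**Corollary 1.** *Under the Generalized Lindelöf Hypothesis, and hence under GRH, every newform satisfies $\mu_g(\Psi)=\mu(\Psi)+O_k(\|\Psi\|_*N^{-\delta})$ with $\delta=\delta(k)>0$.*

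The main step is the following estimate, in which the trivial bound is $O(R)$.

**Theorem 3.** *There are $A,\kappa>0$, depending only on $k$, with the following property. Suppose that $f$ satisfies $\mathrm S(\eta)$. Let $R\ge2$ and $1\le\ell\le R$, and let $W$ be smooth and supported in $[1/R,R]$, with $W^{(j)}\ll_jR^j$. Then*
$$\sum_n b(n)\,b(n+N\ell)\,W(n/N)\ll_{k,\eta}R^AN^{-\kappa\eta}.$$

### 1.3. Comments on the proof and further work

We start from Kohnen's formula [K2] for $c(n)c(n')$ as a sum of cycle integrals of $f$ weighted by a genus character. When $n'-n$ is fixed, the quadratic forms that occur can be assembled into elements of $\mathrm{SL}_2(\mathbb Q)$, and the genus character becomes the metaplectic multiplier. A relation of this kind also underlies the trace identity in [K1]. For the mass of an integral weight form, identities involving half-integral weight forms go back to Biró [Bi].

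The closest earlier work is that of Nelson [N2], who reduces prime level QUE in integral weight to Eisenstein observables. From it we take the idea of applying Cauchy–Schwarz to a varying vector in a fixed metaplectic representation, within the method of Michel and Venkatesh [MV]. The final unfolding follows Holowinsky [Ho]. The passage from zero density estimates to subconvexity for almost all forms follows [ST, BTZ, HT].

Three things are not proved here.

* The weight and eigenvalue aspects considered in [LR] are not treated.
* The exceptional set in Theorem 1 remains, because we do not prove $\mathrm S(\eta)$ for every $f$. See [Mu, N2, Mi] for work on that problem.
* We do not treat the pushforward by $z\mapsto z$. In integral weight the Fricke involution identifies the two pushforwards, but in half-integral weight it does not. The map $z\mapsto Nz$ is the one governed by the coefficients $c(n)$ with $n\asymp N$.

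## 2. Overview of the argument

### 2.1. Reduction to sums of Fourier coefficients

For $\psi$ compactly supported in $(0,\infty)$ let
$$P_{\ell,\psi}(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(4)}\psi(\operatorname{Im}\gamma z)\,e(\ell\operatorname{Re}\gamma z).$$
Two cusps of $\Gamma_0(4N)$ lie above $\infty$ under $z\mapsto Nz$, with ramification degrees $w=N$ and $w=1$. Write $b_w(n)$ for the normalized coefficients of $g$ there, so that $b_N=b$. For $\ell\ge0$, unfolding gives
$$\mu_g(P_{\ell,\psi})=\sum_{w\in\{1,N\}}\sum_n b_w(n)\overline{b_w(n+w\ell)}\,W_{\ell,\psi}(n/w),\tag{2.1}$$
where
$$W_{\ell,\psi}(x)=(x(x+\ell))^{k/2-1/4}\int_0^\infty\psi(y)\,y^{k-3/2}e^{-2\pi(2x+\ell)y}\,dy.$$
Negative $\ell$ are covered by complex conjugation. The cusp $w=1$ carries little mass, and the terms $\ell\ne0$ determine the term $\ell=0$. In this way Theorem 2 reduces to Theorem 3.

### 2.2. Estimating the sums of Fourier coefficients

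In Section 6 we transform the sum in Theorem 3 into a superposition of inner products $\langle\mathcal Ch',\overline Fh\rangle$. Here $F$ is the lift of $f$ to the group, $h$ and $h'$ are metaplectic functions of small level, and $\mathcal C$ is an isometry acting only at the prime $N$. In Section 7 we remove $\mathcal Ch'$ by an amplified Cauchy–Schwarz inequality. What remains is QUE for $f$, which follows from $\mathrm S(\eta)$. High in the cusp we use Fourier expansions instead.

### 2.3. Notation

The letters $A$ (large) and $\kappa$ (small) denote positive constants depending only on $k$, which may change from line to line. Implied constants may depend on $k,\eta,\varepsilon$, and $N$ is large. Put
$$\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\bar{\mathbf n}(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad\mathbf t(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},$$
and $K_p=\mathrm{SL}_2(\mathbb Z_p)$. For $m\ge1$ let $\mathbf t_m\in\mathrm{SL}_2(\mathbb A)$ have component $\mathbf t(p^{-j})$ at each $p^j\,\|\,m$, and be trivial elsewhere.

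Give $\mathcal X=\mathrm{SL}_2(\mathbb Q)\backslash\mathrm{SL}_2(\mathbb A)$ its probability measure, and write $\rho$ for right translation. The height $\operatorname{ht}(z)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\operatorname{Im}\gamma z$ is also regarded as a function on $\mathcal X$. The norms $\|\cdot\|_{C^j}$ are sup norms of derivatives at the real place.

Let $F$ be the lift of $f$ to $\mathcal X$, scaled so that $\|F\|=1$. On $\mathrm{SL}_2(\mathbb R)$ it is proportional to $f(xi)j(x,i)^{-2k}$. By [HL],
$$\|f\|^2:=\iint_{\Gamma_0(N)\backslash\mathbb H}y^{2k}|f|^2\,\frac{dx\,dy}{y^2}\asymp NL(1,\operatorname{Sym}^2f)\gg N^{1-\varepsilon}.\tag{2.2}$$
Parseval's identity at the two cusps of $\Gamma_0(N)$ and Deligne's bound then give
$$\int_{\operatorname{ht}>H}|F|^2\ll N^\varepsilon H^{-1}e^{-H/N}\qquad(H\ge1).\tag{2.3}$$

## 3. Lemmas on $L$-functions

**Lemma 3.1.** *For every $\varepsilon>0$ there is $\eta>0$ such that $\mathrm S(\eta)$ fails for only $O(X^\varepsilon)$ forms $f$ with $N\le X$.*

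*Proof.* We use two known results. Let $\Pi$ denote a cuspidal representation of $\mathrm{PGL}_3$.

(a) There is an absolute constant $B$ with the following property [BTZ, HT]. Let $\pi_0$ be a Dirichlet character or a cuspidal representation of $\mathrm{PGL}_2$. Then the functions $L(s,\Pi\times\pi_0)$ with $C(\Pi)\le T$ have altogether $O((C(\pi_0)T)^{B\theta+\varepsilon})$ zeros with $\operatorname{Re}s\ge1-\theta$ and $|\operatorname{Im}s|\le T$.

(b) If $0<\theta<\frac12$ and $L(s,\Pi\times\pi)$ has no zero with $\operatorname{Re}s\ge1-\theta$ and $|\operatorname{Im}s|\le6$, then [ST, Theorem 1.1]
$$L(\tfrac12,\Pi\times\pi)\ll|L(\tfrac32,\Pi\times\pi)|^2\,C(\Pi\times\pi)^{1/4-\theta/10^9}.$$

We may assume $X/2<N\le X$. Since the level is prime, $\operatorname{Sym}^2f$ is cuspidal, has conductor $N^2$ and determines $f$. Put $\eta=\theta/10^{10}$. There are $O(X^{3\eta})$ representations $\pi_0$ with $C(\pi_0)\ll X^\eta$. Apply (a) to each, with $T\asymp X^2$. Outside a set of $O(X^{O(\theta)+\varepsilon})$ forms, the hypothesis of (b) then holds for every $\pi$ in the definition of $\mathrm S(\eta)$, including the characters $\pi_0|\cdot|^{it}$. The value at $\frac32$ is bounded and the conductor is $O(N^{2d+3\eta})$, so $\mathrm S(\eta)$ follows. Now take $\theta$ small. ∎

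**Lemma 3.2.** *There is an absolute constant $j_0$ with the following property. Suppose that $f$ satisfies $\mathrm S(\eta)$ and that $N\nmid m$. Let $\Phi$ be a compactly supported $C^{j_0}$ function on $\mathcal X$, invariant under an open subgroup of $\prod_pK_p$ containing $K_N$. Then*
$$\int_{\mathcal X}\rho(\mathbf t_m)F\cdot\overline F\,\Phi=\langle\rho(\mathbf t_m)F,F\rangle\int_{\mathcal X}\Phi+O\big(m^AN^{-\eta/3}\|\Phi\|_{C^{j_0}}\big).$$

*Proof.* Put $F_1=\rho(\mathbf t_m)F$. Away from $N$, the function $F_1\overline F$ is invariant under the Hecke congruence subgroup of level $m^2$. By averaging we may assume that $\Phi$ is too. All the functions then extend to $\mathrm{PGL}_2(\mathbb Q)\backslash\mathrm{PGL}_2(\mathbb A)$, where we expand $\Phi$ spectrally. The only one-dimensional representation that occurs is the trivial one, and it gives the main term.

Let $\Phi_\pi$ be the component of $\Phi$ in a cuspidal representation $\pi$, whose conductor divides $m^2$. Ichino's formula [Ic] expresses $|\int F_1\overline F\Phi_\pi|^2$ as a constant times
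$$\frac{L(\frac12,\pi)L(\frac12,\operatorname{Sym}^2f\times\pi)}{L(1,\operatorname{Sym}^2f)^2L(1,\operatorname{Sym}^2\pi)}$$
times local factors at the places dividing $mN\infty$. Each local factor is, up to a bounded Euler factor, the integral of a product of three matrix coefficients. For unit vectors these factors are bounded as follows.

* At $N$ the factor is $O(1/N)$, by [N1, §4].
* At infinity it is $O(1)$, since the matrix coefficient of $F$ is square integrable.
* At the primes dividing $m$ the product is $O(m^A)$. This follows from the decay of matrix coefficients [MV, §2.5], as $f$ is tempered and $\pi$ satisfies the Kim–Sarnak bound.

We use $\mathrm S(\eta)$ when $C(\pi)\le N^\eta$ and convexity otherwise. With [HL] this gives
$$\int F_1\overline F\,\Phi_\pi\ll m^AC(\pi)^2N^{-\eta/2+\varepsilon}\|\Phi_\pi\|.$$

For the Eisenstein series induced from a unitary character $\chi$, the Rankin–Selberg method gives the same formula with global factor
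$$\frac{|L(\frac12,\chi)L(\frac12,\operatorname{Sym}^2f\times\chi)|^2}{|L(1,\chi^2)|^2L(1,\operatorname{Sym}^2f)^2}$$
and the same local integrals [MV, Lemma 3.4.2]. So the same bound holds for the continuous spectrum.

Finally apply Cauchy–Schwarz over the spectrum. By Weyl's law, a fixed power of the Casimir operator applied to $\Phi$ absorbs the archimedean part of $C(\pi)$ and makes the sum converge. ∎

## 4. Averages and products of coefficients

At each of the six cusps $\mathfrak a$ of $\Gamma_0(4N)$, scaled to have width one, write the coefficients of $g$ as $b_{\mathfrak a}(n)n^{k/2-1/4}$ with $n\in\frac14\mathbb Z_{>0}$.

**Lemma 4.1.** *Put $S_{\mathfrak a}(x)=\sum_{n\le x}|b_{\mathfrak a}(n)|^2$. Then $S_{\mathfrak a}(x)\ll x/N$ for $x\ge N$, and $S_{\mathfrak a}(x)\ll N^\varepsilon(x/N)^{1/4}$ for $x\le N$. Consequently $\mu_g(\operatorname{ht}>H)\ll N^\varepsilon H^{-1/4}$.*

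*Proof.* In the coordinate at $\mathfrak a$, the nonzero lower left entries of the group are at least $N$ in size. So the strip $0\le\operatorname{Re}z<1$, $\operatorname{Im}z>1/x$ covers each point of the quotient $O(1+x/N)$ times [Iw, Lemma 2.10]. Parseval's identity gives the first bound.

For the second we use the Hecke relations, in the spirit of [So]. For $p\nmid2N$ the correspondence $T_{p^2}$ preserves each cusp and acts there by the usual formula, up to constants of modulus one. That formula at the index $p^2n$, with Deligne's bound, gives
$$|b_{\mathfrak a}(n)|\le2|b_{\mathfrak a}(p^2n)|+|b_{\mathfrak a}(p^4n)|.$$
Square this and sum over $n\le x$ and $p\in[P,2P]$, where $(2P)^4=N/x$ may be assumed large. Each index on the right occurs $O(\log N)$ times, so
$$\frac P{\log P}\,S_{\mathfrak a}(x)\ll S_{\mathfrak a}(N)\log N.$$

Lastly, the mass above height $H$ is $\ll\sum_{\mathfrak a}\sum_n|b_{\mathfrak a}(n)|^2e^{-nH/N}$. ∎

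We recall two results of Kohnen [K2]. Let $D_0$ be a fundamental discriminant with $(-1)^kD_0>0$. First, for $N\nmid m$,
$$c(|D_0|m^2)=\alpha(m)\,c(|D_0|),\qquad\alpha(m)=\sum_{j\mid m}\mu(j)\Big(\frac{D_0}j\Big)j^{k-1}a(m/j),\tag{4.1}$$
where $\mu(j)$ is the Möbius function.

Next let $\mathcal Q_\Delta$ be the set of integral binary quadratic forms $Q=[q_1,q_2,q_3]$ of discriminant $\Delta$ with $N\mid q_1$. For $\Delta>0$ let $C_Q$ be the geodesic
$$Q_z:=(q_1|z|^2+q_2x+q_3)/y=0,$$
taken modulo the stabilizer $\Gamma_Q$ of $Q$ in $\Gamma_0(N)$ and oriented equivariantly under $\mathrm{SL}_2(\mathbb R)$. The genus character $\chi_{D_0}(Q)$ is zero if $(q_1,q_2,q_3,D_0)>1$. Otherwise it equals $(\frac{D_0}r)$ for any value $r$ of $Q$ prime to $D_0$. Theorem 3 of [K2] states that, for any discriminant $D''$ of the same sign as $D_0$,
$$c(|D_0|)\,c(|D''|)=\frac{C_k}{\|f\|^2}\sum_{Q\in\mathcal Q_{D_0D''}/\Gamma_0(N)}\chi_{D_0}(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}dz,\tag{4.2}$$
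where $C_k$ depends only on $k$.

We need a version without the assumption that one discriminant is fundamental. Let $n'=n+N\ell<N^2$, and suppose that $D=(-1)^kn$ and $D'=(-1)^kn'$ are discriminants. Write
$$D=D_0u^2s^2,\qquad u\mid(2\ell)^\infty,\qquad(s,2\ell)=1.$$
Then $s$ is prime to $N$ and to $D'$. For $Q\in\mathcal Q_{nn'/u^2}$ put
$$e=(s,q_1,q_2,q_3),\qquad\omega(Q)=\Big(\frac{D'}e\Big)\chi_{D_0}(Q/e).$$

**Lemma 4.2.** *We have*
$$c(n)c(n')=\frac{C_k\,\alpha(u)}{\|f\|^2}\sum_{Q\in\mathcal Q_{nn'/u^2}/\Gamma_0(N)}\omega(Q)\int_{C_Q}f(z)Q(z,1)^{k-1}dz.$$

*Proof.* Write $\chi_0=(\frac{D_0}\cdot)$ and $\chi'=(\frac{D'}\cdot)$. For $m\mid s$, inverting (4.1) gives
$$a(m)c(n')=\sum_{j\mid m}\chi'(j)j^{k-1}c(n'm^2/j^2).$$
Since $\alpha$ is multiplicative, it follows that
$$c(n)c(n')=\alpha(u)\sum_{j\mid s}(\mu\chi_0*\chi')(j)\,j^{k-1}\,c(|D_0|)\,c(n's^2/j^2).$$
Apply (4.2) to each term and multiply the forms by $j$. A form $Q$ then receives the weight $\sum_{j\mid e}(\mu\chi_0*\chi')(j)\chi_{D_0}(Q/j)$. As $\chi_{D_0}(Q/j)=\chi_0(e/j)\chi_{D_0}(Q/e)$, this weight is $\omega(Q)$. ∎

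## 5. Lemmas on the metaplectic group

We use Kubota's model; see [Ge]. The double cover of $\mathrm{SL}_2(\mathbb Q_v)$ consists of pairs $(\gamma,\pm1)$. Its cocycle is the Hilbert symbol
$$\Big(\frac{\mathrm x(\gamma\gamma')}{\mathrm x(\gamma)},\frac{\mathrm x(\gamma\gamma')}{\mathrm x(\gamma')}\Big)_v,\tag{5.1}$$
where $\mathrm x(\gamma)=\gamma_{21}$ if $\gamma_{21}\ne0$, and $\mathrm x(\gamma)=\gamma_{22}$ otherwise. We lift $\mathbf n,\bar{\mathbf n},\mathbf t$ with the sign $+1$. Then $\mathbf n$ and $\bar{\mathbf n}$ are homomorphisms, they are normalized by $\mathbf t(a)$ in the usual way, and $\mathbf t(a)\mathbf t(a')=(a,a')_v\,\mathbf t(aa')$.

For odd $p$, the group $K_p$ embeds in the cover by $\gamma\mapsto(\gamma,s_p(\gamma))$. Here $s_p(\gamma)=(\gamma_{21},\gamma_{22})_p$ if $0<|\gamma_{21}|_p<1$, and $s_p(\gamma)=1$ otherwise. If $8\mid M$ and $p\mid M$, the principal congruence subgroup $K_p(M)$ embeds by $\gamma\mapsto(\gamma,1)$. The group $\mathrm{SL}_2(\mathbb Q)$ embeds in the adelic cover by $\gamma\mapsto\prod_v(\gamma,1)$.

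A function is *genuine* if it is odd in the sign. Let $\mathbf 1_p$ be the genuine function supported above $K_p$ and equal to one on $K_p$. Let $\mathcal H$ be the $L^2$-space of genuine functions on the cover of $\mathcal X$.

**Lemma 5.1.** *Let $p$ be odd and let $v\in\mathcal H$ be $K_p$-invariant. Then*
$$\Big\|\sum_{j\bmod p}\rho(\bar{\mathbf n}(j/p))v\Big\|=\sqrt p\,\|v\|.$$
*If $m$ is odd and $v$ is $K_p$-invariant for all $p\mid m$, then $|\langle\rho(\mathbf t_m)v,v\rangle|\le\|v\|^2\prod_{p\mid m}p^{-1/2}$.*

*Proof.* Let $w_p=\left(\begin{smallmatrix}0&-p\\1/p&0\end{smallmatrix}\right)$. For $p\nmid j$, (5.1) gives
$$\bar{\mathbf n}(j/p)=\Big(\frac jp\Big)\,\mathbf n(p/j)\,(w_p,1)\,\mathbf t(j)\,\mathbf n(p/j).\tag{5.2}$$
So $\langle\rho(\bar{\mathbf n}(j/p))v,v\rangle$ is a constant times $(\frac jp)$. These terms sum to zero, which proves the first claim.

If $p^i\,\|\,m$, then $\mathbf t(p^{-i})\bar{\mathbf n}(j/p)=\bar{\mathbf n}(p^{2i-1}j)\mathbf t(p^{-i})$. Hence the first $v$ in $\langle\rho(\mathbf t_m)v,v\rangle$ may be replaced by its average under the $\bar{\mathbf n}(j/p)$. Do this for each $p\mid m$ and apply the first claim. ∎

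In particular the operator
$$\mathcal C=N^{-1/2}\sum_{j\bmod N}\rho(g_j),\qquad g_j=\mathbf t(1/N)\,\bar{\mathbf n}(j/N)\quad\text{(at the place }N),$$
is an isometry on the $K_N$-invariant vectors of $\mathcal H$.

For odd $m$ let $\mathsf S_m$ be the Hecke operator of the double coset of $\mathbf t_m$. It is a sum of $m^2\prod_{p\mid m}(1+1/p)$ translations. Let $\mathsf T_p$ be $p^{-1}\mathsf S_p$, multiplied by $1$ or $i$ so as to be self-adjoint; this is Shimura's $T_{p^2}$, normalized. Put $\mathsf T_p'=\mathsf T_p^2-1$. Since $\lambda^2+(\lambda^2-1)^2\ge\frac34$ for real $\lambda$, every $K_p$-invariant $v$ satisfies
$$\|v\|^2\le\tfrac43\big(\|\mathsf T_pv\|^2+\|\mathsf T_p'v\|^2\big).\tag{5.3}$$
Counting paths in the $(p+1)$-regular tree shows that $\mathsf T_p,\mathsf T_p'$ and their squares are linear combinations of the $p^{-i}\mathsf S_{p^i}$, $0\le i\le4$, with bounded coefficients. In $\mathsf T_p$ and $\mathsf T_p'$ the coefficient of the identity is $0$ and $1/p$ respectively.

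## 6. The summation formula

Fix $\ell\le Z\le N^{1/2}$. Call a genuine function
$$\varphi=\varphi_\infty\,\varphi_S\prod_{p\nmid2\ell}\mathbf 1_p$$
on the adelic cover *$Z$-admissible* if it satisfies the following two conditions.

* The function $\varphi_\infty$ is smooth and supported on matrices with entries $O(Z^A)$. Its derivatives of order $j$ are $O_j(Z^{A(j+1)})$.
* The function $\varphi_S$ lives at the primes dividing $2\ell$, is $O(Z^A)$, and is supported where $\ell\gamma$ is integral. It is invariant on both sides under $\prod_{p\mid2\ell}K_p(M)$, where $8\ell\mid M\mid(2\ell)^\infty$ and $M\ll Z^A$.

For such $\varphi$ put
$$\mathcal K_\varphi(x,y)=\sum_{\gamma\in\mathrm{SL}_2(\mathbb Q)}\varphi(x^{-1}\gamma y),\qquad\mathcal J(\varphi)=N^{-1/2}\int_{\mathcal X}F(x)\sum_{j\bmod N}\mathcal K_\varphi(xg_j,x)\,dx.$$

**Proposition 6.1.** *Let $\ell,R,W$ be as in Theorem 3, and let $d\mid(2\ell)^\infty$ with $Rd\le Z\le N^{1/2}$. Let $n_0$ be a class modulo $16\ell d$ on which $(nn',(2\ell)^\infty)=d$ and on which $D$ and $D'$ are discriminants. Then there is a $Z$-admissible $\varphi$ such that*
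$$\sum_{n\equiv n_0}b(n)b(n')W(n/N)\ll Z^AN^\varepsilon\big(|\mathcal J(\varphi)|+N^{-1/2}\big).$$

The class $n_0$ fixes the valuation and the square class of $D$ at each $p\mid2\ell$. So $u$ and $\alpha(u)$ are constant on it.

### 6.1. Proof of Proposition 6.1. Step 1: From forms to matrices

To $n\equiv n_0$ and $Q\in\mathcal Q_{nn'/u^2}$ attach
$$\gamma=\frac1{N\ell}\begin{pmatrix}n+n'-2uq_2&-4uq_3\\4uq_1&n+n'+2uq_2\end{pmatrix}.$$
This has determinant one, because $(n+n')^2-4nn'=N^2\ell^2$. Put $\tau=\operatorname{tr}\gamma$ and $Q_\gamma=[\gamma_{21},\gamma_{22}-\gamma_{11},-\gamma_{12}]$. Then
$$\tau-2=\frac{4n}{N\ell},\qquad\tau+2=\frac{4n'}{N\ell},\qquad Q_\gamma=\frac{4u}{N\ell}\,Q,\tag{6.1}$$
so $\gamma$ determines $(n,Q)$. Conjugation of $\gamma$ corresponds to change of variables in $Q$.

Fix an even $\phi\in C_c^\infty(\mathbb R)$ with integral one. As in Shintani's theta lift,
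$$\iint_{\Gamma_Q\backslash\mathbb H}f(z)Q_\gamma(z,1)^k\,\phi((Q_\gamma)_z)\,\frac{dx\,dy}{y^2}=\pm\int_{C_Q}f(z)Q_\gamma(z,1)^{k-1}dz,\tag{6.2}$$
with a sign independent of $Q$. To check this, move $Q_\gamma$ to $[0,\beta,0]$ with $\beta>0$, and write $z=re^{i\theta}$. Then $(Q_\gamma)_z=\beta\cot\theta$ and the measure is $dr\,d\theta/(r\sin^2\theta)$. The $r$-integral does not depend on $\theta$, by Cauchy's theorem, and the $\theta$-integral equals $1/\beta$.

For $\gamma\in\mathrm{SL}_2(\mathbb R)$ put $x_\gamma=\ell(\tau-2)/4$ and
$$\varphi_\infty(\gamma)=W(x_\gamma)\,\big(x_\gamma(x_\gamma+\ell)\big)^{1/4-k/2}\,Q_\gamma(i,1)^k\,\phi((Q_\gamma)_i).$$
This is supported in $\tau>2$. Since $|Q_\gamma(i,1)|^2=(Q_\gamma)_i^2+\tau^2-4$, it satisfies the bounds required for admissibility.

By (5.1), the section $\gamma\mapsto(\gamma,1)$ is continuous away from the set $\{\gamma_{21}=0,\ \gamma_{22}<0\}$. It is therefore continuous on $\tau>2$, and by connectedness of $\mathrm{SL}_2(\mathbb R)$ it commutes with conjugation there. We use it to regard $\varphi_\infty$ as a genuine function.

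Now combine Lemma 4.2 with (6.2). We collect $N^{1/2-k}$ from the normalization of $b$, then $N^{k-1}$ from (6.1), and $O(N^\varepsilon)$ from (2.2). So the sum in the proposition is $O(Z^AN^{-1/2+\varepsilon}|\mathcal I|)$, where
$$\mathcal I=\int_{\Gamma_0(N)\backslash\mathrm{SL}_2(\mathbb R)}F(x)\sum_{(n,Q)}\omega(Q)\,\varphi_\infty(x^{-1}\gamma x)\,dx$$
and the measure has total mass one.

### 6.2. Step 2: Three reductions

*The terms with $N\mid n$.* For these, $N\mid q_2$ and $N^2\mid q_1q_3$. So either $\ell\gamma$ or its conjugate by $\operatorname{diag}(N,1)$ is integral. The number of such $\gamma$ that contribute at $z=xi$ is $O(Z^A(\operatorname{ht}(z)+\operatorname{ht}(Nz)))$. By (2.3) and Cauchy–Schwarz on dyadic ranges, $\int|F|\operatorname{ht}\ll N^\varepsilon$. The Fricke involution gives the same bound with $\operatorname{ht}(Nz)$.

Hence these terms contribute $O(Z^AN^\varepsilon)$, with any weights of size $O(Z^A)$. We may remove or insert them freely, and we now assume $N\nmid n$.

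*The sign of $Q$.* The summand is unchanged under $Q\mapsto-Q$. Since $(2uq_2)^2\equiv(n+n')^2\not\equiv0\pmod N$, exactly one of $\pm Q$ satisfies
$$n+n'+2uq_2\equiv0\pmod N.\tag{6.3}$$
This condition is $\Gamma_0(N)$-invariant. We impose it at the cost of a factor $2$.

*The leading coefficient.* For $p\mid2\ell$ consider the condition that $v_p(q_1)$ equals the valuation of the content of $Q$. It holds on at least a third of each $K_p$-orbit of forms. Let $\vartheta_p$ be its indicator function divided by that proportion, and let $\vartheta=\prod_{p\mid2\ell}\vartheta_p$.

Put $M=(16\ell d)^2$. On our forms $\vartheta$ depends only on $Q$ modulo $M$, and it has mean one on each orbit. Since $\Gamma_0(N)$ surjects onto $\mathrm{SL}_2(\mathbb Z/M\mathbb Z)$, we may insert $\vartheta(Q)$ into $\mathcal I$, provided we integrate over the quotient by $\Gamma_0(N)\cap\Gamma(M)$. In particular $q_1\ne0$ from now on.

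### 6.3. Step 3: The genus character

Call a prime *good* if it does not divide $2N\ell$. We claim that
$$\omega(Q)=\Omega(n,Q)\cdot(\gamma_{21},\tau-2)_N\Big(\frac DN\Big)\prod_{p\text{ good}}s_p(\gamma),\tag{6.4}$$
where
$$\Omega(n,Q)=\prod_{p\mid2\ell}(\gamma_{21},\tau-2)_p\,(uN\ell,D)_p\prod_{p\mid(2\ell,D_0)}(q_1,D)_p\,1_{p\nmid q_1}.$$

The form $Q/e$ is primitive at every good $p\mid D$. Otherwise $p^2$ would divide its discriminant $D_0D's^2/e^2$, so $p$ would divide $s/e$, contrary to the definition of $e$. Thus both sides of (6.4) vanish exactly when some $p\mid(2\ell,D_0)$ divides $q_1$.

Suppose that they do not vanish. Choose a value $r$ of $Q/e$ that is prime to the good primes dividing $D$, and such that $er$ is $p$-adically close to $q_1$ for each $p\mid2\ell$. By Hilbert reciprocity,
$$\chi_{D_0}(Q/e)=\prod_{p\mid D_0}(r,D)_p.\tag{6.5}$$

Let $p$ be good. If $p\mid\gamma_{21}$, then $\gamma_{22}(\tau\pm2)\equiv(\gamma_{22}\pm1)^2\pmod p$. Hence $s_p(\gamma)=(\gamma_{21},\tau\pm2)_p$ whenever $\tau\pm2$ is a unit. This is trivially true for $p\nmid\gamma_{21}$ as well. By (6.1) we may use $\tau-2$ if $p\nmid D$, and $\tau+2$ if $p\mid D$. Therefore
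$$\prod_{p\text{ good}}s_p(\gamma)=\prod_{p\text{ good}}(\gamma_{21},\tau-2)_p\prod_{\substack{p\text{ good}\\p\mid D}}(\gamma_{21},DD')_p.\tag{6.6}$$
As $\tau>2$, the first product on the right equals $\prod_{p\mid2N\ell}(\gamma_{21},\tau-2)_p$.

For the second product, note that $\gamma_{21}$ equals $uN\ell q_1$ up to a square. Also $(q_1,DD')_p=(er,DD')_p$, since the product of two values of $Q$ has the form $x^2-DD'y^2$. So for good $p\mid D$,
$$(\gamma_{21},DD')_p=(e,D')_p\,(r,D)_p\,(uN\ell e,D)_p.$$
Multiply over these primes. By (6.5) and reciprocity, the three factors give respectively
$$\Big(\frac{D'}e\Big),\qquad\chi_{D_0}(Q/e)\prod_{p\mid(2\ell,D_0)}(r,D)_p,\qquad\prod_{p\mid2N\ell}(uN\ell e,D)_p.$$
Finally, $(e,D)_p=1$ if $p\mid2N\ell$ and $p\nmid D_0$, while $(er,D)_p=(q_1,D)_p$ for $p\mid2\ell$, and $(uN\ell,D)_N=(\frac DN)$. Inserting all this into (6.6) proves (6.4).

### 6.4. Step 4: The local test functions

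*The primes dividing $2\ell$.* Use (6.1) to define $n$ and $Q$ for $p$-adic $\gamma$. Put $\varphi_S(\gamma,1)=\vartheta(Q)\Omega(n,Q)$ if $n$ and $Q$ are integral and $n\equiv n_0\pmod{16\ell d}$, and put $\varphi_S(\gamma,1)=0$ otherwise.

On the support, $v_p(q_1)$ and $v_p(n)$ are at most $v_p(d)$. So the value depends only on $(n,Q)$ modulo $16\ell d$. Multiplying $\gamma$ on either side by an element of $K_p(M)$ preserves this class. It changes $\gamma_{21}$ by a square factor, so the cocycle (5.1) is trivial. Thus $\varphi_S$ is invariant on both sides, and $\varphi=\varphi_\infty\varphi_S\prod_{p\nmid2\ell}\mathbf 1_p$ is admissible.

*The prime $N$.* The sum $\sum_j\mathcal K_\varphi(xg_j,y)$ is the kernel obtained on replacing $\mathbf 1_N$ by
$$\varphi_N(g)=\sum_{j\bmod N}\mathbf 1_N(g_j^{-1}g).$$
Let $I\subset K_N$ be the subgroup where $N\mid\gamma_{21}$. Then $\varphi_N$ is the restriction of a spherical Hecke function to $I\,\mathbf t(1/N)K_N$, so it is $I$-invariant on both sides. Its support consists of the matrices whose second row is integral and whose first row has valuation $-1$. When $N\nmid n$, this says exactly that $Q$ is $N$-integral, that $N\mid q_1$ and that (6.3) holds.

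In that case $a=\gamma_{11}$ has valuation $-1$, and (5.1) gives
$$(\gamma,1)=(a,a\gamma_{21})_N\,(N,Na)_N\cdot\mathbf t(1/N)\,\bar{\mathbf n}\Big(\frac{\gamma_{21}}{aN^2}\Big)\,\mathbf t(Na)\,\mathbf n\Big(\frac{\gamma_{12}}a\Big).$$
Hence
$$\varphi_N(\gamma,1)=\Big(\frac{-1}N\Big)(\gamma_{21},a)_N\Big(\frac{Na}N\Big).$$
Now $\tau-2\in a(1+N\mathbb Z_N)$ and $Na\equiv4n/\ell\pmod N$. So $\varphi_N(\gamma,1)$ equals $(\gamma_{21},\tau-2)_N(\frac DN)$ up to a sign independent of $\gamma$.

*The good primes.* Here $\gamma\in K_p$ exactly when $n$ and $Q$ are $p$-integral, and then $\mathbf 1_p(\gamma,1)=s_p(\gamma)$.

By (6.4) and strong approximation we conclude that
$$\mathcal I=\pm2\sqrt N\,\mathcal J(\varphi)+O(Z^AN^\varepsilon).$$
This proves the proposition. ∎

## 7. An amplified bound

**Proposition 7.1.** *If $f$ satisfies $\mathrm S(\eta)$ and $\varphi$ is $Z$-admissible, then $\mathcal J(\varphi)\ll Z^AN^{-\kappa\eta}$.*

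### 7.1. Proof of Proposition 7.1. Step 1: Separating the variables

Let $K(M)=\prod_{p\mid M}K_p(M)\prod_{p\nmid M}K_p$. On the real group, the Dirac mass can be written as $\mathsf D*\phi'+\phi''$, where $\mathsf D$ is an invariant differential operator and $\phi',\phi''\in C_c^{j_0}$ [DL]. Using this twice, we write $\varphi$ as a sum of four convolutions $\varphi_1*\varphi_2*\varphi_3$. Here $\varphi_1$ is admissible, and $\varphi_2,\varphi_3$ are fixed $C_c^{j_0}$ functions tensored with the idempotent of $K(M)$.

Each convolution contributes to $\mathcal J(\varphi)$ the quantity
$$\int_{\mathcal X}\big\langle\mathcal C\rho(\varphi_1)h'_z,\ \overline Fh_z\big\rangle\,dz,\qquad h'_z=\mathcal K_{\varphi_2}(\cdot,z),\quad h_z=\overline{\mathcal K_{\varphi_3}(z,\cdot)}.$$
The set where $\operatorname{ht}(z)\asymp H$ has measure $O(1/H)$. For such $z$, the functions $h_z$ and $h'_z$ are supported at height $\asymp H$ and have $C^{j_0}$-norm $O(Z^AH)$. In particular $\|h_z'\|\ll Z^AH^{1/2}$.

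Put $\mathcal R=(\mathcal C\rho(\varphi_1))^*$, so that $\|\mathcal R\|\ll Z^A$. The contribution is then
$$\ll Z^A\sum_{H\text{ dyadic}}H^{1/2}\sup_h\|\mathcal R(\overline Fh)\|,\tag{7.1}$$
where $h$ runs over genuine $K(M)$-invariant functions supported at height $\asymp H$ with $\|h\|_{C^{j_0}}\le1$. By (2.3), the terms with $H>N^2$ are negligible.

### 7.2. Step 2: Amplification

Let $P$ be a small fixed power of $N$, and let $p$ run over the primes in $[P,2P]$ that do not divide $\ell$. Suppose that $\xi\in\mathcal H$ is invariant under these $K_p$ and is supported at height $O(N^2)$. Let $\Lambda(\xi)$ be the least number such that
$$\Big\|\sum_p\beta_p\mathsf T_p\xi\Big\|^2+\Big\|\sum_p\beta_p\mathsf T'_p\xi\Big\|^2\le\Lambda(\xi)\sum_p|\beta_p|^2$$
for all complex $\beta_p$. We claim that
$$\|\mathcal R\xi\|^2\ll Z^AN^\varepsilon P^{-1}\Lambda(\xi).\tag{7.2}$$

The operator $\mathcal R$ commutes with $\mathsf T_p$. The vectors $\mathsf T_p\xi$ and $\mathsf T'_p\xi$ are supported at height at most $N^3$. So (5.3) gives
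$$\frac P{\log P}\|\mathcal R\xi\|^2\ll\sum_p\big(\|\mathcal R\mathsf T_p\xi\|^2+\|\mathcal R\mathsf T'_p\xi\|^2\big)\le2\Lambda(\xi)\,\|\mathcal R1_{\operatorname{ht}\le N^3}\|_{\mathrm{HS}}^2,$$
where HS denotes the Hilbert–Schmidt norm. The translations in $\mathcal C$ change heights by a factor at most $N^2$, and $\mathcal C$ is an isometry on $K_N$-invariant vectors. Hence
$$\|\mathcal R1_{\operatorname{ht}\le N^3}\|_{\mathrm{HS}}^2\le\int_{\operatorname{ht}(x)\le N^5}\int_{\mathcal X}|\mathcal K_{\varphi_1}(x,y)|^2\,dy\,dx\ll Z^A\int_{\operatorname{ht}(x)\le N^5}\operatorname{ht}(x)\,dx\ll Z^A\log N.$$
This proves (7.2). Put $H_0=C_0MP^4$, with $C_0$ a large constant.

### 7.3. Step 3: The range $H\le H_0$

Take $\xi=\overline Fh$, and let $m\mid(pp')^4$ for two of our primes $p,p'$. The function $\rho(\mathbf t_m)h\cdot\overline h$ descends to $\mathcal X$ and is $K_N$-invariant. So Lemma 3.2 gives
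$$\langle\rho(\mathbf t_m)\xi,\xi\rangle=\overline{\langle\rho(\mathbf t_m)F,F\rangle}\,\langle\rho(\mathbf t_m)h,h\rangle+O(P^AN^{-\eta/3}).$$
The first inner product on the right is $O(1/m)$, by Deligne's bound. The second is bounded by Lemma 5.1, and $\|h\|^2\ll1/H$. Therefore
$$m^{-1}\langle\mathsf S_m\xi,\xi\rangle\ll H^{-1}\prod_{p\mid m}p^{-1/2}+P^AN^{-\eta/3}.$$

Apply this with the expansions at the end of Section 5. The Gram matrices of the $\mathsf T_p\xi$ and of the $\mathsf T'_p\xi$ have diagonal entries $O(1/H)$ and off-diagonal entries $O(1/(HP))$, up to errors $O(P^AN^{-\eta/3})$. Summing along rows,
$$H\Lambda(\xi)\ll1+Z^AP^AN^{-\eta/3}.\tag{7.3}$$

### 7.4. Step 4: The range $H_0<H\le N^2$

Let $B$ be the upper triangular subgroup. The part of $\mathcal X$ with $\operatorname{ht}>1$ is identified with the part $y>1$ of $B(\mathbb Q)\backslash\mathrm{SL}_2(\mathbb A)$. There we use Iwasawa coordinates $\mathbf n(x)\mathbf t(\sqrt y)\mathbf k$, with $x\in\mathbb Q\backslash\mathbb A$. All the functions below, and their images under $\mathsf T_p$ and $\mathsf T'_p$, are supported in this region. We expand them in Fourier series in $x$, with frequencies $\nu\in\mathbb Q$.

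In the real variable $x$, the function $h$ has period $M$ and derivative $O(1/H)$. So it differs from its constant term $h_0$ by $O(M/H)=O(P^{-4})$. The function $\overline Fh_0$ has only nonzero frequencies in $N^{-1}\mathbb Z$, and those with $|\nu|>N$ contribute an exponentially small amount. Let $\xi$ be the remaining part. By (2.3),
$$H\|\xi\|^2\ll N^\varepsilon,\qquad H\|\overline Fh-\xi\|^2\ll N^\varepsilon P^{-8}.\tag{7.4}$$

In these coordinates $\mathsf T_p$ is given by Shimura's formula
$$\mathsf T_p=V_p+E_p+V_p^*.$$
The three terms come from the cosets $\mathbf t(1/p)$, $\mathbf n(j/p)$ and $\mathbf n(j)\mathbf t(p)$. The operator $V_p$ is an isometry that multiplies frequencies by $p^2$. By (5.2), $E_p$ multiplies each Fourier component by $1/p$ times a quadratic Gauss sum, so $\|E_p\|\le p^{-1/2}$. It follows that, in operator norm,
$$\mathsf T'_p=V_p^2+V_pV_p^*+V_p^{*2}+O(p^{-1/2}).$$

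Every frequency that occurs has nonzero numerator of size $N^{O(1)}$. It is therefore divisible by $p^2$ for only $O(\log N)$ primes $p$. We treat the terms in three groups.

* The vectors $V_p\xi$, $V_p^2\xi$ and $V_pV_p^*\xi$ involve only frequencies divisible by $p^2$. By Cauchy–Schwarz at each frequency, they contribute $O(\|\xi\|^2\log N)$ to $\Lambda(\xi)$.
* The vectors $V_p^*\xi$ and $V_p^{*2}\xi$ contribute the same, since $\sum_p\|V_p^*\xi\|^2\ll\|\xi\|^2\log N$.
* The terms of norm $O(p^{-1/2})$ contribute $O(\|\xi\|^2)$.

Thus
$$H\Lambda(\xi)\ll N^\varepsilon.\tag{7.5}$$

Combining (7.1)–(7.5), we obtain
$$|\mathcal J(\varphi)|^2\ll Z^AN^\varepsilon\big(P^{-1}+P^AN^{-\eta/3}\big).$$
Taking $P=N^{\eta/(3A+3)}$ proves the proposition. ∎

## 8. Proof of Quantum Unique Ergodicity

### 8.1. Proof of Theorem 3

Let $U=2^8R^4N^\theta$, where $\theta$ is a small multiple of $\eta$, and let $Z=RU$. By Lemma 4.1 the sum is $O(R)$, so we may assume $Z\le N^{1/2}$.

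We first discard the $n$ for which $d=(nn',(2\ell)^\infty)$ exceeds $U$. For these, one of $n,n'$ has the form $|D_0|u^2s^2$ as in Section 4, with $u^2>\sqrt U/(8\ell)$. By (4.1) and Deligne's bound,
$$|b(|D_0|u^2s^2)|\ll u^\varepsilon|b(|D_0|s^2)|.$$
There are $O(N^\varepsilon)$ possible $u$, since $u\mid(2\ell)^\infty$. By Lemma 4.1, the sum of $|b|^2$ over such indices up to $2NR$ is $O(N^\varepsilon(R^2/\sqrt U)^{1/4})$. By Cauchy–Schwarz, the discarded terms contribute $O(N^\varepsilon RU^{-1/16})$.

The remaining $n$ with $b(n)b(n')\neq0$ fall into $O(Z^A)$ classes of the kind in Proposition 6.1. Propositions 6.1 and 7.1 now bound the whole sum by
$$\ll N^\varepsilon RU^{-1/16}+Z^AN^{-\kappa\eta}.$$
Taking $\theta$ small enough completes the proof. ∎

### 8.2. Proof of Theorems 1 and 2

Assume $\mathrm S(\eta)$ and $\|\Psi\|_*\le1$. Fix a smooth $\psi\ge0$ supported in $[1,2]$ with $\int\psi(y)y^{-2}dy=2\pi$, the area of $\Gamma_0(4)\backslash\mathbb H$. Let $Y$ be a small power of $N$, and let $E^Y=P_{0,\psi(Y\cdot)}$.

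Mellin inversion and a shift to the critical line give $E^Y=Y+O(\sqrt{Y\operatorname{ht}})$. Also $E^Y$ vanishes where $\operatorname{ht}>Y$. So Lemma 4.1 gives $\mu_g(|E^Y/Y-1|)\ll N^\varepsilon Y^{-1/4}$, and hence
$$\mu_g(\Psi)-\mu(\Psi)=\frac1Y\,\mu_g\big((\Psi-\mu(\Psi))E^Y\big)+O(N^\varepsilon Y^{-1/4}).\tag{8.1}$$

Write $\Psi-\mu(\Psi)=\sum_\ell\Psi_\ell(y)e(\ell x)$ and put $\psi_\ell(y)=\psi(Yy)\Psi_\ell(y)$. Then
$$(\Psi-\mu(\Psi))E^Y=\sum_\ell P_{\ell,\psi_\ell}.$$
The spectral expansion of $\Psi$ and the unitarity of the scattering matrix give $\Psi_0(y)\ll\sqrt y$. So the term $\ell=0$ contributes $O(Y^{-1/2})$ to (8.1).

For $\ell\ge1$ we use (2.1). Since $\psi_\ell\ll1$,
$$x^jW_{\ell,\psi_\ell}^{(j)}(x)\ll_je^{-(x+\ell)/Y}.$$
We may therefore restrict smoothly to $x,\ell\le Y^2$, with a negligible error. Put $R=Y^{24}$. For each $\ell$ the remaining terms are bounded as follows.

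* The cusp $w=1$ contributes $O(YN^{-1/4+\varepsilon})$, by Lemma 4.1.
* At the cusp $w=N$, the range $x\le2/R$ contributes $O(N^\varepsilon R^{-1/8}Y)=O(N^\varepsilon Y^{-2})$, by Lemma 4.1 and Cauchy–Schwarz.
* The rest is $O(R^AN^{-\kappa\eta})$, by Theorem 3.

Negative $\ell$ are handled in the same way. Inserting these bounds into (8.1), we get
$$\mu_g(\Psi)-\mu(\Psi)\ll N^\varepsilon Y^{-1/4}+Y^AN^{-\kappa\eta}.$$
Choosing $Y=N^{\kappa\eta/(A+1)}$ proves Theorem 2. Theorem 1 follows from Theorem 2 and Lemma 3.1. ∎
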